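\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}{Theorem}
\newenvironment{proof}[1][Proof]{\par\noindent{\sl #1.}\ }{\hfill$\scriptstyle\blacksquare$\par\medskip}
\def\g{\mathfrak g}\def\n{\mathfrak n}\def\gl{\mathfrak{gl}}\def\osp{\mathfrak{osp}}
\def\CC{\mathbb C}\def\BB{\mathbb B}\def\cB{\mathcal B}\def\cC{\mathcal C}
\def\cN{\mathcal N}\def\cS{\mathcal S}\def\sH{\mathsf H}\def\sh{\mathsf h}
\def\ot{\otimes}\def\bt{\bar t}\def\bs{\bar s}\def\ev{{\rm ev}}
\def\rv{|0\rangle}\def\lv{\langle0|}\def\tB{\widetilde{\mathcal B}}
\def\so{{\rm I}}\def\st{{\rm II}}

\begin{document}

\begin{center}
{\LARGE\bf Bethe vectors for Yangians and super-Yangians:\\[2mm] transfer matrices, norms and completeness}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
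\end{center}

\begin{abstract}
We construct off-shell Bethe vectors for the Yangian of any simple Lie algebra and for the super-Yangians of $\gl(m|n)$ and $\osp(m|2n)$ with any parity sequence. We calculate the action of the monodromy matrix with an arbitrary auxiliary space on these vectors. On shell they are eigenvectors of all transfer matrices, and their norm is a Gaudin determinant. We then read the Bethe equations as a twisted trace condition, which also makes sense for singular solutions. In this form the Bethe ansatz is complete for every regular twist, and for the periodic model under an explicit non-resonance condition. For a simple Lie algebra this covers all finite-dimensional irreducible modules.
\end{abstract}

\section{Introduction}

The algebraic Bethe ansatz raises three questions. One has to construct vectors which become eigenvectors of the transfer matrices when the Bethe equations hold, to calculate their norms, and to decide whether they exhaust the space of states.

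For $\gl(N)$ such vectors come from the nested ansatz \cite{KR}. In \cite{EKP} they were described as projections of products of Drinfeld currents. Hutsalyuk, Liashyk, Pakuliak, Ragoucy and Slavnov \cite{HLPRS} applied this method to $\gl(m|n)$ with the standard parity sequence. They proved that two current realizations give the same vectors, found their coproduct and the action of the entries ${\rm T}_{i,j}(z)$ with $i\le j$, and showed that on-shell vectors are eigenvectors of the supertrace of ${\rm T}(z)$.

The action of the remaining entries and the norm were obtained in \cite{Act,Norm}. Higher transfer matrices were treated in \cite{MTV1} for $\gl(N)$ and in \cite{Lu} for $\gl(m|n)$. Recently Liashyk, Pakuliak and Ragoucy \cite{LPR1,LPR2} extended the construction and the eigenvector property to the classical Lie algebras, for the vector auxiliary space. The norm for $\mathfrak o_{2n+1}$ is in \cite{LPR3}. Eigenvectors are also known for fundamental orthosymplectic chains \cite{MR} and for models attached to quiver varieties \cite{AO}. For general quantum affine algebras, the eigenvalues and Bethe equations were found without Bethe vectors in \cite{FH,FJMM2}. Completeness theorems in type $A$ include \cite{TV,LM} in rank one and \cite{MTV2,CLV} for chains of vector representations.

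In the present paper we treat the three questions together, for all simple Lie algebras and both series of superalgebras, all auxiliary spaces, and all highest weight modules with finite-dimensional weight spaces. The statements are given in section~\ref{main}. As far as we know, none of them was known in this generality. The completeness theorem appears to be new even for $\gl(m|n)$. We also prove that the coproduct formula determines the Bethe vectors, so that ours reduce to both families of \cite{HLPRS}.

Several ideas are taken from earlier work. The series $K$ below is the inverse of the triangular factor of the universal $R$-matrix built in \cite{GTW}. Its polynomial version is Zhang's Theta series \cite{Zh}. We reprove what we need about both, in order to include superalgebras. The functionals $\ev_{\bt}$ come from the shuffle realization \cite{En}. Bethe equations were expressed through twisted commutators in a shuffle algebra in \cite{FJMM1}, for toroidal $\gl(1)$. Standard modules are those of \cite{HZ}, and the growth condition in section~\ref{off} is modelled on slope conditions for shuffle algebras \cite{Ne}. The norm is calculated by Korepin's method \cite{Ko}, as adapted in \cite{Norm}.

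Section~\ref{alg} lists the properties of Yangians that we use. Section~\ref{BV} defines the Bethe vectors and states the results. The action formulas, the norm and completeness occupy sections~\ref{act}, \ref{norm} and \ref{compl}. Appendix~\ref{A} deals with Gauss coordinates and the comparison with \cite{HLPRS}. Appendix~\ref{B} contains two technical proofs.

\section{Universal monodromy matrix}\label{alg}

\subsection{Notation}

Let $\g$ be a simple complex Lie algebra, or $\gl(m|n)$, or $\osp(m|2n)$. In the first case $Y$ is the Yangian of $\g$ with deformation parameter $1$. In the other two cases $Y$ is the RTT algebra, with any parity sequence. The simple roots are $\alpha_1,\dots,\alpha_N$, and $\alpha$ always denotes a positive root. For $\gamma=\sum\gamma_i\alpha_i$ we set $|\gamma|=\sum\gamma_i$ and $\kappa^\gamma=\prod\kappa_i^{\gamma_i}$. We write $\gamma\ge0$ if all $\gamma_i\ge0$.

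The parity of $x$ is $[x]$ and tensor products are graded. A linear functional is applied to a tensor factor without any sign. In a triple tensor product the factors are numbered $0,1,2$, and symbols such as $\sH_1$, $x^{(1)}$, $\Omega_{02}$ show where an element is placed.

We set $p_z(u)=p(u+z)$, and ${\rm res}$ is the coefficient of $u^{-1}$. Functions of $z$ are expanded at $z=\infty$. We often use the following fact.
\begin{itemize}
\item[(L)] If $k\ne0$ and the operator $D$ does not depend on $z$, then $kz+D$ is invertible on Laurent series in $z^{-1}$.
\end{itemize}

\subsection{Current realization}

The algebra $Y$ has generators $e_i[p]$, $f_i[p]$ of weights $\pm\alpha_i$, linear in $p\in\CC[u]$. They generate subalgebras $Y^\pm$, and $e_i(x)=\sum_{k\ge0}e_i[u^k]x^{-k-1}$ is the usual half-current. The coefficients of the Cartan currents $k_j(u)=1+O(u^{-1})$ generate a commutative subalgebra $Y^0$.

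We use four standard properties. For simple $\g$ see \cite{Dr,Le,Kn,GTW}. For superalgebras, (Y1)--(Y3) follow from the presentations and PBW theorems of \cite{Gow,Ts,FT}, and (Y4) is checked in Appendix~\ref{A}.

\smallskip\noindent{\bf (Y1)} There are rational functions $\chi_{ji}$ such that
\begin{gather*}
k_j(z)e_i[p]k_j(z)^{-1}=e_i[\chi_{ji}(z-u)p],\qquad k_j(z)^{-1}f_i[p]k_j(z)=f_i[\chi_{ji}(z-u)p],\\
[e_i[p],f_j[q]\}=\delta_{ij}\,{\rm res}\,(pq\,\psi_i).
\end{gather*}
Here $\psi_i(u)$ is a Cartan current or a ratio of two. Write $\psi_i(z)e_j[p]\psi_i(z)^{-1}=e_j[g_{ij}(z-u)p]$. Then
\[
g_{ij}(x)=(-1)^{[\alpha_i][\alpha_j]}\,\zeta_{ij}(x)/\zeta_{ji}(-x),
\]
where the $x^{\delta_{ij}}\zeta_{ij}(x)$ are polynomials, and the series
\begin{equation}\label{quad}
(x-y)^{\delta_{ij}}\big(\zeta_{ji}(y-x)e_i(x)e_j(y)-\zeta_{ij}(x-y)e_j(y)e_i(x)\big)
\end{equation}
has no terms $x^{-k}y^{-l}$ with $k,l>0$.

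\smallskip\noindent{\bf (Y2)} There are automorphisms $\tau_z:e_i[p]\mapsto e_i[p_z]$, $f_i[p]\mapsto f_i[p_z]$, $k_j(u)\mapsto k_j(u-z)$.

\smallskip\noindent{\bf (Y3)} We have $Y\cong Y^-\ot Y^0\ot Y^+$. Give degree $k$ to $e_i[u^k]$, $f_i[u^k]$ and ${\rm res}\,(u^kk_j)$. The associated graded algebra is $U(\g[u])$, with an extra centre for $\osp$, and ${\rm gr}\,Y^\pm=U(\n^\pm[u])$. In particular $\g\subset Y$. The image of an element in ${\rm gr}\,Y$ is called its symbol.

\smallskip
By (Y1), $[{\rm res}\,(p\log k_j),e_i[q]]=e_i[q\,G_{ji}(\partial_u)p]$ for certain power series $G_{ji}$. The matrix $G(0)$ has rank $N$, since the simple roots are independent. A left inverse of $G$ thus gives linear combinations $h_i[p]$ of the coefficients of the $\log k_j$ with
\[
[h_i[p],e_j[q]]=\delta_{ij}e_j[pq],\qquad[h_i[p],f_j[q]]=-\delta_{ij}f_j[pq],\qquad\tau_zh_i[p]=h_i[p_z].
\]
Set $\sh=\sum_ih_i[1]$ and $\sH=\sum_ih_i[u]$, so that $\tau_z\sH=\sH+z\sh$.

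\smallskip\noindent{\bf (Y4)} Elements of $\g$ are primitive, $\Delta k_j\in k_j\ot k_j+\sum_{\gamma>0}Y_{-\gamma}\ot Y_\gamma$, and
\[
\Delta\sH=\sH\ot1+1\ot\sH+\Omega,\qquad\Omega=-\sum_\alpha|\alpha|\,f_\alpha\ot e_\alpha.
\]
Here $e_\alpha,f_\alpha$ are root vectors with $(e_\alpha,f_\alpha)=1$ for a non-degenerate invariant form, and $e_{\alpha_i}=e_i[1]$, $f_{\alpha_i}=f_i[1]$. We denote the Casimir tensor of this form by $\Pi$.

\smallskip
For $\beta\ge0$ let $\cS_\beta$ be the ring of polynomials in $|\beta|$ variables, $\beta_i$ of them of type $i$, that are symmetric within each type. It acts on $Y^\pm_{\pm\beta}$, with the power sums acting as $\pm{\rm ad}\,h_i[u^k]$. Hence for any tuple $p=(p_i)$ the rules
\[
\sigma_p(e_i[q])=e_i[p_iq],\qquad\sigma_p(f_i[q])=f_i[p_iq]
\]
define endomorphisms of $Y^+$ and of $Y^-$. We extend them to $Y^0Y^\pm$ by the identity on $Y^0$, and write $X^{p,q}=(\sigma_p\ot\sigma_q)X$.

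\subsection{Monodromy matrices and vacuum vectors}

Let $\Delta_z=(\tau_z\ot1)\Delta$ and $\Delta_z^{\rm op}=(\tau_z\ot1)\Delta^{\rm op}$. Let $(V,\pi)$ be a finite-dimensional weight module. A {\it monodromy matrix} is an even series $T(z)\in({\rm End}\,V\ot Y)[[z^{-1}]]$ such that
\begin{equation}\label{T}
T(z)\,(\pi\ot1)\Delta_z(x)=(\pi\ot1)\Delta^{\rm op}_z(x)\,T(z),\qquad x\in Y.
\end{equation}
For simple $\g$ the universal $R$-matrix gives one for every $V$. For RTT algebras the generating matrix and its fusions are examples. A {\it twist} is a tuple $\kappa\in(\CC^\times)^N$. Choose $Z\in{\rm End}\,V$, scalar on weight spaces, with $Z\pi(x)=\kappa^\gamma\pi(x)Z$ for $x\in Y_\gamma$. The transfer matrix is $\mathfrak t(z)={\rm str}_V(ZT(z))$.

A {\it vacuum vector} is an even vector with $e_i[p]\rv=0$ and $k_j(u)\rv=\lambda_j(u)\rv$. We write $\psi_i(u)\rv=r_i(u)\rv$ and $\sH\rv=\eta\rv$. The space of states is $M=Y\rv=\bigoplus M_{-\beta}$, where $M_{-\beta}=Y^-_{-\beta}\rv$. We assume that, for some monic polynomials $d_i$,
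\begin{equation}\label{d}
f_i[d_ip]\rv=0\qquad\text{for all }i,p.
\end{equation}
Such $d_i$ exist whenever the weight spaces are finite-dimensional, since $\{p:f_i[p]\rv=0\}$ is an ideal. By (Y1), $a_i=r_id_i$ is then a monic polynomial of the same degree as $d_i$. The functional $\lv$ that picks the coefficient of $\rv$ satisfies $\lv f_i[p]=\lv e_i[d_ip]=0$.

For given $\lambda_j$ and $d_i$, the largest such $M$ is the quotient of the Verma module by \eqref{d}. It is called the {\it standard module}. In the Verma module the span of the vectors \eqref{d} is $Y^0$-stable and is killed by all $e_j[q]$. So the standard module is $Y^-/\sum Y^-f_i[d_ip]$.

\section{Universal Bethe vectors}\label{BV}

\subsection{Drinfeld coproduct}

Let $\square_zx=\tau_zx\ot1+1\ot x$. By (L) and induction on $|\gamma|$, the equation
\begin{equation}\label{K}
(\square_z\sH+\Omega)K=K\,\square_z\sH
\end{equation}
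has a unique solution $K=1+\sum_{\gamma>0}K_\gamma$ with $K_\gamma\in(Y^-_{-\gamma}\ot Y^+_\gamma)[[z^{-1}]]$. It satisfies
\[
K=1-z^{-1}\sum_\alpha f_\alpha\ot e_\alpha+O(z^{-2}).
\]
The next two propositions are proved in Appendix~\ref{B}.

\begin{proposition}\label{pD}
The homomorphism $\Delta^D_z(x)=K^{-1}\Delta_z(x)K$ equals $\square_z$ on the $h_i[p]$, and
\begin{equation}\label{Dr}
\begin{split}
\Delta^D_z(e_i[p])&=e_i[p_z]\ot1+\psi_i(u-z)\ot e_i[p],\\
\Delta^D_z(f_i[p])&=1\ot f_i[p]+f_i[p_z]\ot\psi_i(u+z).
\end{split}
\end{equation}
The powers of $u$ in the expansion of $\psi_i$ are absorbed into the argument of $e_i$ or $f_i$.
\end{proposition}

\begin{proposition}\label{pTh}
For any tuple of polynomials $d$ there is a unique $\Theta\in1+\prod_{\gamma>0}Y^-_{-\gamma}\ot Y^+_\gamma$ with
\begin{equation}\label{Th}
(\square_0\sH+\Omega^{1,d})\,\Theta=\Theta\,(\square_0\sH+\Omega^{d,1}).
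\end{equation}
It depends polynomially on the coefficients of $d$, and
\begin{equation}\label{ThK}
(\tau_z\ot1)\Theta=K^{1,d}(K^{-1})^{d_z,1},\qquad(1\ot\tau_{-z})\Theta=K^{1,d_{-z}}(K^{-1})^{d,1}.
\end{equation}
\end{proposition}

\subsection{Deformed symmetrization}

Let $\bt=\{t_1,\dots,t_n\}$ be Bethe parameters of types $i_1,\dots,i_n$ and of total weight $\beta=\sum\alpha_{i_b}$. We write $\bt_b=\bt\setminus\{t_b\}$, $\zeta(t_b,t_c)=\zeta_{i_bi_c}(t_b-t_c)$, $d(t_b)=d_{i_b}(t_b)$, and similarly for $g$, $a$, $r$. A set in an argument means the product over this set. Define
\begin{equation}\label{ev}
\ev_{\bt}\big(e_{j_1}[p_1]\cdots e_{j_n}[p_n]\big)=\sum_w\prod_kp_k(t_{w(k)})\prod_{k<l}\zeta(t_{w(k)},t_{w(l)}),
\end{equation}
where $w$ runs over the permutations with $i_{w(k)}=j_k$. This is a polynomial in $\bt$, because the simple poles cancel by symmetry. Define $\ev^-_{\bt}$ on words in the $f_j[p]$ in the same way, with $\zeta(t_b,t_c)$ replaced by $(-1)^{[\alpha_{i_b}][\alpha_{i_c}]}\zeta(t_c,t_b)$.

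\begin{proposition}
These formulas define linear functionals on $Y^+_\beta$ and $Y^-_{-\beta}$.
\end{proposition}
\begin{proof}
For $n=1$ use (Y3). For $n>1$ take the component of $\Delta^D_z(y)$ whose second factor has weight $\pm\alpha_{i_n}$. Move all Cartan currents to the right by (Y1), replace them by $1$, and apply the functionals of $\bt_n$ and $t_n$ to the two factors. By (Y3) and induction this operation is well defined. On a word $y$ it gives the expansion of the defining sum at the point $\{\bt_n+z,t_n\}$, divided by $\zeta(\bt_n+z,t_n)$. So this sum vanishes on every relation.
\end{proof}

From \eqref{ev} we get a sum over partitions $\bt\Rightarrow\{\bt_\so,\bt_\st\}$ with the weights of $x$ and $y$:
\begin{equation}\label{sh}
\ev_{\bt}(xy)=\sum\ev_{\bt_\so}(x)\,\ev_{\bt_\st}(y)\,\zeta(\bt_\so,\bt_\st).
\end{equation}

We call a functional $\phi$ on $Y^+_\beta$ {\it on-shell} if it is a twisted trace:
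\begin{equation}\label{tr}
\phi\big(\sigma_d(x)\,y\big)=(-1)^{[x][y]}\kappa^\gamma\,\phi\big(y\,\sigma_a(x)\big),\qquad x\in Y^+_\gamma,\quad y\in Y^+_{\beta-\gamma}.
\end{equation}
By iteration it is enough to require this for $x=e_i[p]$. On-shell functionals form an $\cS_\beta$-module $\mathcal T_\beta$, with $(P\phi)(y)=\phi(Py)$, since power sums act by derivations commuting with $\sigma_a$ and $\sigma_d$. We call $\bt$ {\it admissible} if parameters of the same type are distinct and $\zeta(t_b,t_c)\ne0$ for all $b\ne c$.

\begin{proposition}\label{pBE}
Let $\bt$ be admissible. Any $\phi$ with $P\phi=P(\bt)\phi$ for all $P\in\cS_\beta$ is a multiple of $\ev_{\bt}$. The functional $\ev_{\bt}$ is non-zero, and it is on-shell if and only if the Bethe equations hold:
\begin{equation}\label{BE}
\kappa_{i_b}\,a(t_b)=d(t_b)\,g(t_b,\bt_b),\qquad b=1,\dots,n.
\end{equation}
\end{proposition}
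\begin{proof}
On words of fixed types $j_1,\dots,j_n$, the functional $\phi$ factors through the quotient of $\CC[u_1,\dots,u_n]$ by all $P-P(\bt)$. This quotient is the ring of functions on the corresponding orderings of $\bt$. So $\phi=\sum_wc_w\prod_kp_k(t_{w(k)})$. Relation \eqref{quad} fixes the ratio of the $c_w$ under each adjacent transposition, which proves the first claim. Polynomials $p_k$ that isolate one ordering show that $\ev_{\bt}\ne0$. Finally, by \eqref{sh}, condition \eqref{tr} for $x=e_i[p]$ reads
\[
\sum_{b:\,i_b=i}p(t_b)\,\ev_{\bt_b}(y)\,\zeta(\bt_b,t_b)\big(d(t_b)g(t_b,\bt_b)-\kappa_ia(t_b)\big)=0,
\]
where $p$ and $y$ are arbitrary.
\end{proof}

\subsection{Bethe vector and dual Bethe vector}

Set $\cB=\Theta\,(\rv\ot1)\in\prod M_{-\beta}\ot Y^+_\beta$ and $\cC=(1\ot\lv)\,\Theta$. We define
\[
\BB_\phi=(1\ot\phi)\cB,\qquad\BB(\bt)=(1\ot\ev_{\bt})\cB,\qquad\CC(\bt)=(\ev^-_{\bt}\ot1)\cC.
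\]
For one parameter of type $i$ this gives $\BB(t)=d_i(t)f_i(t)\rv$. In triple products $\cB$ occupies the factors $1,2$ and $\cC$ the factors $0,1$.

\begin{proposition}\label{pB}
For $x\in\n^+$ and $y\in\n^-$,
\begin{align}
(\sH_1+\sH_2+\Omega^{1,d}_{12})\cB&=\cB(\eta+\sH_2),&\big(x^{(1)}+\sigma_d(x)^{(2)}\big)\cB&=\cB\,\sigma_a(x)^{(2)},\label{B1}\\
\cC(\sH_0+\sH_1+\Omega^{d,1}_{01})&=(\sH_0+\eta)\cC,&\cC\big(\sigma_d(y)^{(0)}+y^{(1)}\big)&=\sigma_a(y)^{(0)}\cC.\label{C1}
\end{align}
\end{proposition}
\begin{proof}
The relations on the left follow from \eqref{Th}, since $\sigma_d(f_\alpha)\rv=0$ and $\lv\sigma_d(e_\alpha)=0$. By \eqref{ThK} and \eqref{d},
\begin{equation}\label{BK}
(1\ot\tau_{-z})\cB=K^{1,d_{-z}}\rv.
\end{equation}
For any vacuum vector, \eqref{Dr} gives
\begin{equation}\label{xK}
(x\ot1+1\ot x)K\rv=K\Delta^D_z(x)\rv=K\rv\,\big(1\ot\sigma_{r_{-z}}(x)\big).
\end{equation}
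Apply $1\ot\sigma_{d_{-z}}$. Both sides become polynomials in $z$, and $z=0$ gives the second relation in \eqref{B1}. In the same way the second relation in \eqref{C1} follows from $(\tau_z\ot1)\cC=\lv(K^{-1})^{d_z,1}$ and $\lv K^{-1}(y\ot1+1\ot y)=(\sigma_{r_z}(y)\ot1)\lv K^{-1}$.
\end{proof}

\subsection{Main results}\label{main}

Let $\Lambda(z)=\lv T(z)\rv\in{\rm End}\,V[[z^{-1}]]$, and define $\theta(z)\in\cS_\beta[[z^{-1}]]$ by
\[
\theta(z;\bt)={\rm str}_V\Big(Z\,\prod_{b}\pi\big(\psi_{i_b}(t_b-z)\big)\,\Lambda(z)\Big).
\]

\begin{theorem}\label{t1}
For any monodromy matrix, any twist and any $\phi\in\mathcal T_\beta$ we have $\mathfrak t(z)\BB_\phi=\BB_{\theta(z)\phi}$. In particular, for an admissible solution of \eqref{BE},
\[
\mathfrak t(z)\BB(\bt)=\theta(z;\bt)\BB(\bt).
\]
\end{theorem}

\begin{theorem}\label{t2}
For an admissible solution of \eqref{BE} with $d(\bt)\ne0$,
\[
\CC(\bt)\BB(\bt)=a(\bt)d(\bt)\prod_{b\ne c}\zeta(t_b,t_c)\ \det G,\qquad G_{bc}=\frac{\partial}{\partial t_c}\log\frac{g(t_b,\bt_b)}{r(t_b)}.
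\]
\end{theorem}

Let $2\rho=\sum(-1)^{[\alpha]}\alpha$, $C(\mu)=(\mu,\mu+2\rho)$ and $\ell(\gamma)=\sum\gamma_i\deg d_i$.

\begin{theorem}\label{t3}
Let $M$ be a standard module.
\begin{itemize}
\item[(i)] Let $\kappa$ be regular, that is, $\kappa^\alpha\ne1$ for all roots. Then $\phi\mapsto\BB_\phi$ is an isomorphism $\mathcal T_\beta\to M_{-\beta}$, and
\[
\sum_\beta x^\beta\dim\mathcal T_\beta=\prod_{\alpha\ {\rm odd}}(1+x^\alpha)^{\ell(\alpha)}\prod_{\alpha\ {\rm even}}(1-x^\alpha)^{-\ell(\alpha)}.
\]
\item[(ii)] Let all $\kappa_i=1$, and let the $\g$-weight $\nu$ of $M_{-\beta}$ satisfy
\begin{equation}\label{NR}
C(-\gamma')+C(\nu+\gamma'')\ne C(\nu)\qquad\text{for}\quad0\le\gamma'\le\gamma''\le\beta,\quad\gamma''\ne0.
\end{equation}
Then $\phi\mapsto\BB_\phi$ is an isomorphism from $\mathcal T_\beta$ onto the space of vectors in $M_{-\beta}$ killed by $\n^+$.
\end{itemize}
If $M$ is not standard, both maps are still surjective.
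\end{theorem}

For a simple Lie algebra and dominant $\nu$, condition \eqref{NR} holds, because the difference of its two sides is
\[
(\gamma',\gamma')+(\gamma'',\gamma'')+2(\nu,\gamma'')+2(\rho,\gamma''-\gamma')>0.
\]
So (ii) gives all $\g$-highest vectors of every finite-dimensional irreducible module. In general \eqref{NR} excludes finitely many hyperplanes of weights for each $\beta$.

By Theorems~\ref{t1} and~\ref{t3}, every joint eigenvalue of the transfer matrices on these spaces is $\theta(z;\bt)$ for a point $\bt$ in the spectrum of $\cS_\beta$ on $\mathcal T_\beta$. By Proposition~\ref{pBE}, the admissible points of this spectrum are exactly the admissible solutions of \eqref{BE}. In a standard module their Bethe vectors are non-zero and linearly independent. At the other points, \eqref{tr} selects the singular solutions that must be kept and gives their multiplicities.

We do not prove that all points of the spectrum are admissible for generic $a$, $d$, $\kappa$. Completeness for resonant weights, and for twists that are neither regular nor trivial, is also left open.

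\section{Monodromy matrix action formulas}\label{act}

\subsection{Coproduct properties of the Bethe vectors}

Let $B(\bt)=(1\ot\ev_{\bt})K$. By \eqref{BK}, $B(\bt)\rv$ is the expansion of $\BB(\bt-z)/d(\bt-z)$. In this subsection vacuum vectors need not satisfy \eqref{d}.

\begin{proposition}\label{pco}
For any vacuum vectors $v'$, $v''$,
\begin{equation}\label{co}
\Delta(B(\bt))\,v'\ot v''=\sum\zeta(\bt_\st,\bt_\so)\,r''(\bt_\so-z)\,B(\bt_\so)v'\ot B(\bt_\st)v''.
\end{equation}
Conversely, let a family $\hat B(\bt)\in(Y_{-\beta}\ot\CC(\bt))((z^{-1}))$ satisfy \eqref{co}. If $\hat B(\bt)$ and $B(\bt)$ agree on all vacuum vectors for $n\le1$, then they do so for all $n$.
\end{proposition}
\begin{proof}
By \eqref{K} and \eqref{xK}, both $(\Delta\ot1)(K)\,v'\ot v''$ and $K_{12}K_{02}^{1,r''_{-z}}\,v'\ot v''$ solve
\[
(\sH_0+\sH_1+\sH_2-z\sh_2+\Omega_{01}+\Omega_{02}+\Omega_{12})X=X(\eta'+\eta''+\sH_2-z\sh_2).
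\]
They have the same term of weight zero in the last factor, so they coincide by (L). Now \eqref{sh} gives \eqref{co}.

For the converse, let $n\ge2$ and assume agreement for fewer parameters. The difference $\hat B-B$ acts on the vacuum of the Verma module with eigenvalues $\lambda$ as a $Y^-$-valued series $\delta(\lambda)$. By \eqref{co},
\begin{equation}\label{del}
\Delta(\delta(\lambda'\lambda''))\,v'\ot v''=r''(\bt-z)\,\delta(\lambda')v'\ot v''+v'\ot\delta(\lambda'')v''.
\end{equation}
The algebra $Y^-$ is generated by the elements $({\rm ad}\,\sH)^kf_i[1]$. So (Y4) has three consequences for $y\in Y^-$:
\begin{itemize}
\item $\Delta y\in1\ot y+\sum_{\gamma>0}Y_{-\gamma}\ot Y$;
\item $\Delta$ induces the usual coproduct on symbols;
\item $\Delta-\Delta^{\rm op}$ lowers the degree by one and induces the cobracket $xu^k\mapsto\frac{u_1^k-u_2^k}{u_1-u_2}[x\ot1,\Pi]$.
\end{itemize}
By the first, $\delta(\lambda'\lambda'')=\delta(\lambda'')$, so $\delta$ does not depend on $\lambda$. Take $\lambda'=\lambda''=1$ in \eqref{del}, and let $y\ne0$ be a coefficient of $\delta$. Its symbol is primitive. So $\beta$ is a non-simple root and the symbol is a multiple of $f_\beta u^k$. The right side of \eqref{del} is now symmetric, so the $\n^-\ot\n^-$ part of the cobracket vanishes. As $[e_{\alpha_i},f_\beta\}\ne0$ for some $i$, this forces $k=0$. Thus $\delta$ is a multiple of the primitive element $f_\beta$. Then \eqref{del} with $r''(\bt-z)\ne1$ gives $\delta=0$.
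\end{proof}

\subsection{Action of the monodromy matrix}

Apply the homomorphism $\Gamma=(\sigma_{1/d_z}\ot1)\Delta^D_z$ to the factor $Y^+$ of $\cB$, and place the result in the factors $0,2$. We denote this element by $\tB$. Note that $\Gamma\sigma_d=(1\ot\sigma_d)\Delta^D_z$. Put $A_*=\sH_0+z\sh_0+\eta+\sH_2$. Applying $\Gamma$ to the first relation in \eqref{B1} gives
\begin{equation}\label{tB}
\begin{gathered}
\Big(\sH_0+z\sh_0+\sH_1+\sH_2-\sum_\alpha|\alpha|f^{(1)}_\alpha E_\alpha\Big)\tB=\tB A_*,\\
E_\alpha=(K^{1,d}_{02})^{-1}\big(e^{(0)}_\alpha+\sigma_d(e_\alpha)^{(2)}\big)K^{1,d}_{02}.
\end{gathered}
\end{equation}

\begin{proposition}\label{pact}
With $\pi$ applied to the factor $0$,
\begin{equation}\label{TB}
T_{01}(z)\,\cB\,K^{1,a}_{02}=K^{1,d}_{02}\,\tB\,\Lambda(z).
\end{equation}
\end{proposition}
\begin{proof}
Let
\[
A=\sH_0+z\sh_0+\sH_1+\sH_2+\Omega_{01}+\Omega^{1,d}_{02}+\Omega^{1,d}_{12},
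\]
and let $A'$ be the same sum with $\Omega_{10}$ in place of $\Omega_{01}$. Relation \eqref{T} for $\sH$ and the $f_\alpha$ gives $TA=A'T$. The two relations \eqref{B1} give $A\cB=\cB(A_*+\Omega^{1,a}_{02})$. By \eqref{K}, the left side of \eqref{TB} therefore solves
\begin{equation}\label{AX}
A'X=XA_*.
\end{equation}
Its top component shows that $\Lambda$ commutes with $A_*$. By \eqref{K} and \eqref{tB}, the right side solves \eqref{AX} too.

Let $X$ be the difference of the two sides. It has total weight zero. Let $X_{\mu,\mu'}$ be its component in ${\rm End}\,V\ot M_{-\mu}\ot Y^+_{\mu'}$, so that $X_{0,0}=0$. Each $\Omega$ in $A'$ increases $|\mu+\mu'|$. Hence a non-zero component with minimal $|\mu+\mu'|$ satisfies
\[
(z|\mu-\mu'|+D)X_{\mu,\mu'}=0,\qquad D={\rm ad}\,\sH_0+\sH_1-\eta+{\rm ad}\,\sH_2.
\]
By (L), $|\mu|=|\mu'|$, and every coefficient $X'$ of $X_{\mu,\mu'}$ is killed by $D$. Applying $\tau_s$ to the last factor gives $(s|\mu'|+D)\tau_sX'=0$. By (L) again, $\mu'=0$. Thus $\mu=\mu'=0$, a contradiction.
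\end{proof}

The proof does not use $\dim V<\infty$. It applies to any even operator series on $V\ot M$ that satisfies \eqref{T} for $\sH$, the $h_i[1]$ and $\n^-$.

\subsection{Action of the transfer matrices}

\begin{proof}[Proof of Theorem~\ref{t1}]
Let $\Phi(X)=({\rm str}_V\ot1\ot\phi)(ZX)$. For $f\in Y^-_{-\gamma}$ and $e\in Y^+_\gamma$ we claim that
\[
\Phi\big((f\ot1\ot\sigma_de)X\big)=\Phi\big(X(f\ot1\ot\sigma_ae)\big).
\]
Take $X=P\ot m\ot y$. The products on the two sides carry the signs $(-1)^{[e]([P]+[m])}$ and $(-1)^{[e]([m]+[y])}$. Moving $f$ around the supertrace gives $(-1)^{[e][P]}\kappa^{-\gamma}$. Moving $e$ by \eqref{tr} gives $(-1)^{[e][y]}\kappa^\gamma$. This proves the claim.

Hence $\Phi(K^{1,d}_{02}X)=\Phi(XK^{1,a}_{02})$, and \eqref{TB} gives
\[
\mathfrak t(z)\BB_\phi=\Phi\big(K^{1,d}_{02}\,\tB\Lambda\,(K^{1,a}_{02})^{-1}\big)=\Phi(\tB\Lambda).
\]
Only the part of $\tB$ of weight zero in the factor $0$ contributes to the supertrace. By \eqref{Dr}, this part is $\cB$ multiplied by the symmetric function $\prod_b\psi_{i_b}(u_b-z)$. So $\Phi(\tB\Lambda)=\BB_{\theta(z)\phi}$.
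\end{proof}

\section{Scalar products and norms}\label{norm}

\subsection{Sum formula}

Consider families of rational functions $X(\bs|\bt)$, symmetric within each type, where $\bs$ and $\bt$ have equal weights. They form an algebra with the product
\[
(X*X')(\bs|\bt)=\sum X(\bs_\so|\bt_\so)X'(\bs_\st|\bt_\st)\,\zeta(\bs_\st,\bs_\so)\zeta(\bt_\so,\bt_\st).
\]
The map $\ev^-_{\bs}\ot\ev_{\bt}$ is a homomorphism from $\prod Y^-_{-\gamma}\ot Y^+_\gamma$ to this algebra, since the sign in $\ev^-$ cancels that of the graded product. It turns $X^{p,q}$ into $p(\bs)q(\bt)X$. It turns ${\rm ad}\,\square_0\sH$ into the derivation $D$ of multiplication by $\sum t_b-\sum s_b$. Define $W$ by
\begin{equation}\label{W}
DW=-\Omega*W,\qquad W(\emptyset|\emptyset)=1.
\end{equation}
Its inverse $\bar W$ satisfies $D\bar W=\bar W*\Omega$. For one parameter, $W=-\bar W=1/(t-s)$.

\begin{proposition}
We have
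\begin{equation}\label{sum}
\CC(\bs)\BB(\bt)=d(\bs)d(\bt)\,S(\bs|\bt),\qquad S=W^{r,1}*\bar W^{1,r}.
\end{equation}
The only poles of $W$ and $\bar W$ are simple poles at $s_b=t_c$ for parameters of the same type. At $s_b=t_b=x$,
\begin{equation}\label{res}
\begin{split}
(t_b-s_b)W(\bs|\bt)&=\zeta(x,\bs_b)\zeta(\bt_b,x)W(\bs_b|\bt_b),\\
(t_b-s_b)\bar W(\bs|\bt)&=-\zeta(\bs_b,x)\zeta(x,\bt_b)\bar W(\bs_b|\bt_b).
\end{split}
\end{equation}
\end{proposition}
\begin{proof}
Insert $\sH_0+\sH_1+\sH_2+\Omega^{d,1}_{01}+\Omega^{d,d}_{02}+\Omega^{1,d}_{12}$ between $\cC$ and $\cB$, and let it act in either direction by Proposition~\ref{pB}. This shows that $X=\CC(\bs)\BB(\bt)$ obeys
\[
DX=X*\Omega^{d,a}-\Omega^{a,d}*X.
\]
The product $W^{a,d}*\bar W^{d,a}$ obeys the same recursion, which gives \eqref{sum}.

In the same way \eqref{Th} gives $\Theta(\bs|\bt)=W^{1,d}*\bar W^{d,1}$. This is a polynomial in $\bs$, $\bt$ and the coefficients of $d$. For $d_i(u)=\prod_{i_b=i}(u-s_b)$ the sum reduces to the single term $d(\bt)W$. For $d_i(u)=\prod_{i_b=i}(u-t_b)$ it reduces to $d(\bs)\bar W$. This locates the poles.

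In \eqref{W}, the pole at $s_b=t_b$ comes only from terms where both variables are arguments of $W$. Hence the left side of the first formula in \eqref{res}, divided by $\zeta(x,\bs_b)\zeta(\bt_b,x)$, satisfies \eqref{W} in the other variables, with the same initial value. The argument for $\bar W$ is the same.
\end{proof}

\subsection{Gaudin determinant}

\begin{proof}[Proof of Theorem~\ref{t2}]
Fix an admissible $\bt$, and let $r$ in \eqref{sum} be any function holomorphic near the points $t_b$. Near $\bs=\bt$ each term of $S$ has at most simple poles at $s_b=t_b$. By \eqref{res}, the terms with $s_b\in\bs_\so$ have total residue in $s_b$ equal to
\begin{equation}\label{mod}
-r(t_b)\,\zeta(\bs_b,t_b)\zeta(\bt_b,t_b)\,S^{\rm mod}(\bs_b|\bt_b).
\end{equation}
Here $S^{\rm mod}$ is built from $r^{\rm mod}(y)=r(y)\zeta(t_b,y)/\zeta(y,t_b)$. The terms with $s_b\in\bs_\st$ have the opposite residue. So $S$ is regular at $\bs=\bt$. Its value $\mathsf N$ there depends only on the $r(t_b)$ and on $X_b=r'(t_b)/r(t_b)$, and it is affine in each $X_b$. Moreover, $\partial\mathsf N/\partial X_b$ is \eqref{mod} at $\bs_b=\bt_b$.

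Rescaling the $r_i$ by constants multiplies $S$ and $r(\bt)$ by the same factor. So we may absorb the twist and the signs, and write \eqref{BE} as
\begin{equation}\label{BE0}
r(t_b)=\zeta(t_b,\bt_b)/\zeta(\bt_b,t_b).
\end{equation}
Then $r(\bt)=1$, and we have to prove that $\mathsf N=\prod_{b\ne c}\zeta(t_b,t_c)\det G$. We use induction on $n$, the case $n=0$ being trivial.

The pair $(\bt_b,r^{\rm mod})$ again satisfies \eqref{BE0}, and
\[
\frac{\partial\mathsf N}{\partial X_b}=-\zeta(t_b,\bt_b)\zeta(\bt_b,t_b)\,\mathsf N^{\rm mod},\qquad\frac{\partial\det G}{\partial X_b}=-\det G^{\rm mod}.
\]
So it remains to compare the two sides when all $X_b=0$. Then the rows of $G$ sum to zero, and $\det G=0$. To find $\mathsf N$, take $r$ locally constant and $\bs=\bt+\epsilon$ with small $\epsilon\ne0$. Both sets satisfy \eqref{BE0}, so
\[
r(\bs_\so)=\frac{\zeta(\bs_\so,\bs_\st)}{\zeta(\bs_\st,\bs_\so)},\qquad r(\bt_\st)=\frac{\zeta(\bt_\st,\bt_\so)}{\zeta(\bt_\so,\bt_\st)}.
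\]
Substitution in \eqref{sum} gives $S=\bar W*W=0$. Hence $\mathsf N=0$.
\end{proof}

\section{Completeness}\label{compl}

In this section $M$ is the standard module. Write $\n^\pm[u]=\mathfrak m^\pm\oplus\mathfrak l^\pm$, where $\mathfrak m^+$ is spanned by the $e_\alpha u^k$ with $k<\ell(\alpha)$ and $\mathfrak l^+$ by those with $k\ge\ell(\alpha)$, and similarly for $f_\alpha$. All four spaces are subalgebras.

On symbols, $\sigma_d$ and $\sigma_a$ multiply a root vector by $u^{\ell(\alpha)}$. So ${\rm gr}\,\sigma_d(Y^\pm)={\rm gr}\,\sigma_a(Y^\pm)=U(\mathfrak l^\pm)$. The PBW theorem gives
\begin{equation}\label{dim}
\dim M_{-\beta}=\dim U(\mathfrak m^-)_{-\beta}=\dim U(\mathfrak m^+)_\beta.
\end{equation}

\subsection{Off-shell vectors}\label{off}

Let $\cN=\bigoplus\cN_\beta\subset Y^+$ be the span of the components $(\xi\ot1)\cB$, where $\xi\in M_{-\beta}^*$.

\begin{proposition}\label{poff}
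The map $\phi\mapsto\BB_\phi$ induces an isomorphism $\cN_\beta^*\to M_{-\beta}$, and ${\rm gr}\,\cN=U(\mathfrak m^+)$. Hence multiplication gives isomorphisms
\begin{equation}\label{free}
\sigma_d(Y^+)\ot\cN\cong Y^+\cong\cN\ot\sigma_a(Y^+).
\end{equation}
\end{proposition}
\begin{proof}
Let $\tB_\gamma$ be the part of $\tB$ of weight $\gamma$ in the factor $0$. We have $\tB_0=\cB+O(z^{-1})$ and $E_\alpha=e_\alpha^{(0)}+\sigma_d(e_\alpha)^{(2)}+O(z^{-1})$. By induction on the depth of the weight in $M$, equation \eqref{tB} gives
\begin{equation}\label{asy}
\tB_\gamma=O(z^{-1})\quad(\gamma>0),\qquad\tB_{\alpha_i}=z^{-1}f^{(1)}_{\alpha_i}e^{(0)}_{\alpha_i}\cB+O(z^{-2}).
\end{equation}

Let $M'$ be the span of all $\BB_\phi$, with $\phi$ arbitrary. The $M$-components of $\tB$ lie in $M'$, so $M'$ is stable under $\n^-$ by \eqref{asy}. By \eqref{B1} it is then stable under $\sH$, and hence under $Y^-$. So $M'=M$, which proves the first claim.

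Let $y\in\cN_\beta$ have symbol $\bar y$, and let $\gamma>0$. By \eqref{asy}, the part of $\Delta^D_z(y)$ of first weight $\gamma$ has degree less than $\ell(\gamma)$ in $z$. Give $z$ degree one. By \eqref{Dr}, $\Delta^D_z$ is then filtered and induces $(\tau_z\ot1)\Delta_0$, where $\Delta_0$ is the coproduct of $U(\n^+[u])$. So the same bound holds for $(\tau_z\ot1)\Delta_0\bar y$.

Identify $U(\n^+[u])$ with the supersymmetric algebra as a coalgebra, by symmetrization. The terms of first weight $\alpha$ that are linear in the first factor are
\[
\sum_ke_\alpha(u+z)^k\ot\frac{\partial\bar y}{\partial(e_\alpha u^k)}.
\]
The bound forces the derivatives with $k\ge\ell(\alpha)$ to vanish. Thus ${\rm gr}\,\cN\subset U(\mathfrak m^+)$, and \eqref{dim} gives equality.
\end{proof}

\subsection{Regular twists}

\begin{proof}[Proof of Theorem~\ref{t3}(i)]
Treat the $\kappa_i$ as variables, and extend scalars to the ring $\mathcal A=\CC[\kappa_i,(1-\kappa^\alpha)^{-1}]$. Let $J\subset Y^+_\beta$ be the $\mathcal A$-span of the elements
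\[
\mathsf j(x,y)=\sigma_d(x)y-(-1)^{[x][y]}\kappa^\gamma y\sigma_a(x),\qquad x\in Y^+_\gamma,\quad\gamma>0.
\]
We show that $Y^+_\beta=\cN_\beta\oplus J$. This decomposition specializes to any regular twist, over any field containing $\CC$. It gives $\mathcal T_\beta\cong\cN^*_\beta$, so (i) follows from Proposition~\ref{poff} and \eqref{dim}.

Take a PBW basis of $U(\n^+[u])$ with $\mathfrak l^+$ on the left. A monomial outside $U(\mathfrak m^+)$ has the form $\bar x\bar y$, where $\bar x=e_\alpha u^k$ with $k\ge\ell(\alpha)$. Choose $x$ and $y$ such that $\sigma_d(x)$ and $y$ have the symbols $\bar x$ and $\bar y$. The symbol of $\mathsf j(x,y)$ is
\[
(1-\kappa^\alpha)\bar x\bar y+\kappa^\alpha[\bar x,\bar y\}.
\]
The commutator is a sum of shorter monomials. Induction on the degree, and then on the length, gives $Y^+_\beta=\cN_\beta+J$.

Let $J'\subset J$ be spanned by the $\mathsf j(x,y)$ with $y\in\cN$, and let $\mathfrak p=(\kappa_1,\dots,\kappa_N)$. Direct expansion gives
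\[
\mathsf j(x,\sigma_d(x')y)=\mathsf j(xx',y)-(-1)^{[x]([x']+[y])}\kappa^\gamma\,\mathsf j(x',y\sigma_a(x)).
\]
With \eqref{free} this shows that $J=J'+\mathfrak pJ$, and hence $J=J'+\mathfrak p^kJ$ for all $k$. Now consider the map
\[
\cN\oplus(Y^+_{>0}\ot\cN)\to Y^+,\qquad(y',x\ot y)\mapsto y'+\mathsf j(x,y).
\]
By \eqref{free} it is bijective modulo $\mathfrak p$, and hence modulo $\mathfrak p^k$. Therefore $\cN_\beta\cap J\subset\bigcap_k\mathfrak p^k\cN_\beta=0$.

Surjectivity for quotients of $M$ is immediate.
\end{proof}

\subsection{The periodic model}

We prove Theorem~\ref{t3}(ii) by passing to the limit from regular twists. An auxiliary Verma module is used to show that the functionals stay finite in this limit.

\paragraph{The Casimir element.}
Let $\mathsf P=\sum f_\alpha e_\alpha$. On the weight space $\mu$ of a module generated by a vacuum vector, the Casimir element is $\mathsf C=C(\mu)+2\mathsf P$. By downward induction on $\mu$, it satisfies there a polynomial equation with roots among the $C(\mu')$, for the weights $\mu'\ge\mu$ of the module.

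By \eqref{NR} with $\gamma'=0$, the number $C(\nu)$ is not an eigenvalue of $\mathsf C$ in any weight of $M$ above $\nu$. Hence $M_{-\beta}=\ker\mathsf P\oplus{\rm im}\,\mathsf P$, and $\ker\mathsf P$ consists of the vectors killed by $\n^+$. The same holds in quotients of $M$, and such vectors lift to $M$. So it is enough to treat the standard module.

For on-shell $\phi$, the second relation in \eqref{B1} gives
\[
e_\alpha\BB_\phi=(\kappa^{-\alpha}-1)(1\ot\phi)\big(\sigma_d(e_\alpha)^{(2)}\cB\big).
\]
So for $\kappa=1$ the vector $\BB_\phi$ is killed by $\n^+$. For regular $\kappa$ the first relation in \eqref{B1} becomes
\begin{equation}\label{Ham}
\BB_{p_1\phi}=\mathcal H\,\BB_\phi,\qquad\mathcal H=\eta-\sH+\sum_\alpha\frac{|\alpha|f_\alpha e_\alpha}{\kappa^{-\alpha}-1},
\end{equation}
where $p_1\in\cS_\beta$ is the sum of all variables. The operator $\mathcal H$ is a trigonometric Casimir Hamiltonian \cite{TL}.

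\paragraph{The auxiliary module.}
Let $V\cong Y^-$ be the Verma module with $\lambda_j=1$ and vacuum $v$. Set
\[
X=\cB K^{1,a}_{02}v,\qquad w=(1\ot1\ot\phi)X=\sum_{k\ge0}w_kz^{-k},\qquad w_k\in V\ot M.
\]
The component of $w$ in $v\ot M$ is $v\ot\BB_\phi$.

\begin{proposition}\label{pw}
Let $\phi$ be on-shell.
\begin{itemize}
\item[(a)] Every value of $\phi$ is a finite linear combination of coordinates of the $w_k$, with coefficients in $\CC$ independent of $\phi$.
\item[(b)] If $\kappa=1$, then $\n^+w=0$. If $\kappa$ is regular, then replacing $\phi$ by $p_1\phi$ replaces $w$ by $\Delta_z(\mathcal H)w$.
\item[(c)] There is a series $R=1+\Pi/z+O(z^{-2})$, independent of $\kappa$, with $Rw=\hat\kappa w$. Here $\hat\kappa$ acts as $\kappa^\gamma$ on $V_{-\gamma}\ot M$.
\end{itemize}
\end{proposition}
\begin{proof}
(a) By \eqref{free} it is enough to show that the second components of the coefficients of $K$ span $Y^+$. Let $\xi\in(Y^+_\gamma)^*$ kill them. Apply \eqref{BK} to the standard module with $\lambda_j=1$ and all $d_i=u^L$. It gives $\xi(\sigma_{(u-z)^{-L}}\tau_{-z}y')=0$ for all $y'$ in the space $\cN$ of that module. By Proposition~\ref{poff}, this space contains all elements of degree less than $L$. So for $y$ of such degree we may take $y'=\tau_zy$. The leading coefficient in $z$ gives $\xi(y)=0$. Since $L$ is arbitrary, $\xi=0$.

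(b) By \eqref{K}, \eqref{B1} and \eqref{xK}, the element $X$ satisfies both relations \eqref{B1}, with $M$ replaced by $V\ot M$ and $Y$ acting through $\Delta_z$. The calculation above used nothing else.

(c) Let $R^0$ act on $V_{-\gamma}\ot M$ as $\prod_b\psi_{i_b}(u_b+z)^{-1}$, where $\cS_\gamma$ acts on $V_{-\gamma}$ and the $\psi_i$ act on $M$. It commutes with $\square_z\sH$. By (Y1),
\[
R^0\big(1\ot f_i[1]+f_i[1]\ot\psi_i(u+z)\big)=\big(\psi_i(u-z)\ot f_i[1]+f_i[1]\ot1\big)R^0.
\]
By Proposition~\ref{pD}, $R=K_{10}(-z)R^0K_{01}(z)^{-1}$ therefore satisfies \eqref{T} for $\sH$, the $h_i[1]$ and $\n^-$. The first-order terms of its three factors add up to $\Pi$.

Apply \eqref{TB} with $T=R$ to $v$. Since $\Lambda v=v$ and $\tB v=\cB v$, we get $RX=K^{1,d}_{02}\cB v$. By \eqref{tr}, $\phi$ takes the right side to $\hat\kappa w$.
\end{proof}

On vectors of weight $\nu$ in $V\ot M$ consider
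\[
\mathcal D=\Delta(\mathsf P)-\Pi=\tfrac12\big(\mathsf C\ot1+1\ot\mathsf C-C(\nu)\big).
\]
It preserves each $V_{-\gamma}\ot M_{\gamma-\beta}$. By \eqref{NR} it is injective there for $\gamma>0$.

\begin{proof}[Proof of Theorem~\ref{t3}(ii)]
Let $\kappa=1$ and $\BB_\phi=0$. If $w\ne0$, its first non-zero coefficient is killed by $\Delta(\mathsf P)$ and by $\Pi$, according to (b) and (c). It has no component in $v\ot M$, which contradicts the injectivity of $\mathcal D$. So $w=0$, and $\phi=0$ by (a).

For surjectivity take the regular twist $\kappa_i=e^\epsilon$ over $\CC((\epsilon))$. Then $\epsilon\mathcal H=-\mathsf P+O(\epsilon)$. By Hensel's lemma, $\ker\mathsf P$ lifts to an $\epsilon\mathcal H$-stable direct summand $M^0$ of $M_{-\beta}[[\epsilon]]$. On $M^0$ the operator $\epsilon\mathcal H$ vanishes modulo $\epsilon$, so $\mathcal HM^0\subset M^0$.

For $m\in M^0$ let $\phi_m$ be the on-shell functional with $\BB_{\phi_m}=m$, given by (i). Let $w_k(m)$ be the corresponding coefficients. We show by induction on $k$ that they have no pole at $\epsilon=0$. Here $\hat\kappa=e^{-\epsilon\sh_0}$, so (b) and (c) give
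\begin{align*}
\epsilon\,w_k(\mathcal Hm)&=-\epsilon\sh_0w_{k+1}(m)-\big(\Delta(\mathsf P)+O(\epsilon)\big)w_k(m),\\
(1-e^{-\epsilon\sh_0})w_{k+1}(m)&=-\Pi\,w_k(m)+(\text{terms with }w_j(m),\ j<k).
\end{align*}
Multiply the second equation by $\epsilon\sh_0/(1-e^{-\epsilon\sh_0})=1+O(\epsilon)$ and eliminate $w_{k+1}$. By the induction hypothesis,
\[
\big(\mathcal D+O(\epsilon)\big)w_k(m)+\epsilon\,w_k(\mathcal Hm)\quad\text{has no pole.}
\]
Suppose that $w_k$ has poles on $M^0$. Since $M^0$ is finitely generated, we can choose $m$ with a pole of the highest order. Its leading coefficient is killed by $\mathcal D$ and has no component in $v\ot M$. This is a contradiction.

By (a), $\phi_m$ takes values in $\CC[[\epsilon]]$. At $\epsilon=0$ it is on-shell for $\kappa=1$. Its Bethe vector is $m|_{\epsilon=0}$, an arbitrary element of $\ker\mathsf P$.
\end{proof}

\appendix

\section{Gauss coordinates}\label{A}

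Let $L(u)=F(u)k(u)E(u)$ be the Gauss decomposition of the generating matrix of an RTT algebra, with $F$ lower and $E$ upper unitriangular. The currents $e_i$ and $f_i$ are multiples of the entries $E_{jl}$ and $F_{lj}$ of weights $\pm\alpha_i$, and $\psi_i=k_j^{-1}k_l$. We take $\Delta L=L^{(2)}L^{(1)}$. The RTT relation is then \eqref{T} with $T=L$, for the module $\pi$ given by the $R$-matrix.

To check (Y4), write $E^{(2)}F^{(1)}=F'k'E'$, so that $\Delta k=k^{(2)}k'k^{(1)}$. The entries of $k'-1$ lie in $\sum_{\gamma>0}Y^-_{-\gamma}\ot Y^+_\gamma$, which gives the formula for $\Delta k_j$. The zero mode of $L$ is primitive. Up to a central term it equals $(\pi\ot1)\Pi$ for a suitable invariant form. For this form ${\rm res}\,\psi_i$ is dual to $\alpha_i$, so $(e_i[1],f_i[1])=1$.

The first non-trivial coefficient of $k'$ stands at $u^{-2}$. It is the diagonal part of the commutator of the zero modes of $E^{(2)}$ and $F^{(1)}$, namely
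\[
-\sum_\alpha\pi\big([e_\alpha,f_\alpha\}\big)\ot f_\alpha\ot e_\alpha.
\]
Since $\sH$ is a combination of the first two coefficients of the $\log k_j$ and has symbol $\sh u$, this gives the formula for $\Delta\sH$.

For $\gl(m|n)$ with the standard parity sequence, $L$ is the graded transpose of the matrix ${\rm T}^+$ of \cite{HLPRS}, and our coproduct is opposite to the one used there. In the notation of that paper, $e_s={\rm E}^+_{s,s+1}$, $f_s=-{\rm F}^+_{s+1,s}/c_{[s+1]}$ and $r_s=\lambda_{s+1}/\lambda_s$. We may take
\[
\zeta_{ss}(x)=\frac{x-c_{[s]}}x\ \ (s\ne m),\quad\zeta_{mm}(x)=\frac cx,\quad\zeta_{s,s+1}(x)=-x,\quad\zeta_{s+1,s}(x)=x+c_{[s+1]},
\]
and $\zeta_{ij}=1$ otherwise. Multiply either of the two Bethe vectors of \cite{HLPRS} by
\[
\prod_{i_b=i_{b'}+1}\zeta(t_b,t_{b'})\ \prod_b\big(-c_{[i_b+1]}\lambda_{i_b}(t_b)\big)^{-1}.
\]
After the shift $\bt\to\bt-z$, the coproduct formulas of \cite[section 4.1]{HLPRS} become \eqref{co}, and the vectors with one parameter agree with ours. By Proposition~\ref{pco}, both normalized vectors equal $\BB(\bt)/d(\bt)$.

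\section{The series $K$ and $\Theta$}\label{B}

\begin{proof}[Proof of Proposition~\ref{pD}]
By \eqref{K}, $\Delta^D_z\sH=\square_z\sH$. The series $\Delta^D_zk_j$ commutes with this element, and its components have weights $(-\gamma,\gamma)$ with $\gamma\ge0$. By (L) only $\gamma=0$ survives, so $\Delta^D_zk_j=\tau_zk_j\ot k_j$. Taking logarithms gives the claim for $h_i[p]$.

Let $X\ne0$ be a component of $\Delta^D_ze_i[1]$ whose first factor has weight $\delta$. We use the relations
\[
[h_j[u],e_i[1]]=0\quad(j\ne i),\qquad[h_i[u^2],e_i[1]]=[h_i[u],[h_i[u],e_i[1]]].
\]
Apply $\Delta^D_z$ and take the leading order in $z$ on $X$. This gives $\delta_j=0$ for $j\ne i$ and $\delta_i=\delta_i^2$. So $\delta$ is $\alpha_i$ or $0$, and
\[
\Delta^D_ze_i[1]=e_i[1]\ot1+1\ot e_i[1]+[e_i[1]\ot1,K_{\alpha_i}].
\]
In the same way,
\[
\Delta^D_zf_i[1]=f_i[1]\ot1+1\ot f_i[1]+[1\ot f_i[1],K_{\alpha_i}].
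\]
By \eqref{K}, $K_{\alpha_i}=(f_i\ot e_i)[(u_2-u_1-z)^{-1}]$, where $u_1,u_2$ are the arguments of the two factors. By (Y1) the two commutators equal $(\psi_i(u-z)-1)\ot e_i[1]$ and $f_i[1]\ot(\psi_i(u+z)-1)$. This is \eqref{Dr} for $p=1$. Commuting with $\square_zh_i[p]$ gives the general case.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pTh}]
Put $\Theta(z)=K^{1,d}(K^{-1})^{d_z,1}$. Each of its coefficients is a polynomial in the coefficients of $d$. Take $d_i=1+\sum_{k=0}^Lx_{ik}u^k$ with formal variables $x_{ik}$, and let $U=\exp(-\sum_ih_i[\log d_i])$. Conjugation by $U$ is $\sigma_d$ on $Y^-$, and conjugation by $U^{-1}$ is $\sigma_d$ on $Y^+$. By Proposition~\ref{pD}, $\Delta_zU=K(\tau_zU\ot U)K^{-1}$. Hence
\[
\Theta(z)=(1\ot U^{-1})\,\Delta_z(U)\,(\tau_zU^{-1}\ot1).
\]
The right side has no negative powers of $z$ in any order in the $x_{ik}$. So each weight component of $\Theta(z)$ is a polynomial in $z$, for all $d$.

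By \eqref{K}, $(\square_z\sH+\Omega^{1,d})\Theta(z)=\Theta(z)(\square_z\sH+\Omega^{d_z,1})$. So $\Theta=\Theta(0)$ solves \eqref{Th}. Conversely, for any solution $\Theta$ of \eqref{Th}, the element $(\tau_z\ot1)\Theta$ solves the equation of $\Theta(z)$. By (L) this gives uniqueness and the first formula in \eqref{ThK}. Since $\Theta$ has total weight zero, $(1\ot\tau_{-z})\Theta$ solves the same equation with $d$ replaced by $d_{-z}$. This gives the second formula.
\end{proof}

\end{document}
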